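\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,mathtools,dsfont,geometry,hyperref}

\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\1{{\mathds 1}}
\def\eps{\varepsilon}
\def\e{{\mathbf e}}
\def\la{\lessapprox}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\parskip=4pt

\title[Failure of propagation of chaos for hard spheres]{On the failure of propagation of chaos for hard spheres near vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that molecular chaos can be lost in the Boltzmann-Grad limit. For every $q<3$ we construct a smooth probability density on $\R^3\times\R^3$ which is compactly supported in space, has finite entropy, and is arbitrarily small in $L^\infty$ with the weight $\langle v\rangle^q$, with the following property. If the deterministic hard sphere gas is started from the usual chaotic state with this density, then, along a sequence of diameters tending to zero, its empirical measure remains random at arbitrarily small times. For $q<2$ the energy is finite as well. Thus no deterministic kinetic equation describes the limit for all data of finite mass, energy and entropy. The exponent $3$ is the one above which the Boltzmann equation and the Boltzmann hierarchy are known to be globally well-posed near vacuum. The proof follows an avalanche of collisions from the molecular to the macroscopic scale, by combining an energy estimate with a switching argument.
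\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the question of whether a dilute gas of hard spheres which is chaotic at time zero has to remain chaotic. In the Boltzmann-Grad limit, about $\eps^{-2}$ spheres of diameter $\eps\to0$ move in $\R^3$, and their correlation functions formally converge to a solution of the Boltzmann hierarchy
\[
\partial_t f^{(k)}+\sum_{i=1}^k v_i\cdot\nabla_{x_i}f^{(k)}=\mathcal C^{k+1}f^{(k+1)}.
\]
Propagation of chaos is the assertion that tensorized data $f_0^{\otimes k}$ lead to a tensorized limit $f(t)^{\otimes k}$. It makes the macroscopic state of the gas deterministic, and it turns the hierarchy into the Boltzmann equation
\[
\partial_t f+v\cdot\nabla_xf=Q(f,f).
\]

Lanford \cite{La} proved propagation of chaos for short times (see also \cite{GSRT}), and Illner and Pulvirenti \cite{IP} proved it for all times near vacuum. Deng, Hani and Ma \cite{DHM} reached every time up to which the Boltzmann equation has a solution with a Gaussian bound; see \cite{DJW} for short range potentials. Qi \cite{Qi} recently treated, for short times, a class of unbounded data with Gaussian moments. The Boltzmann equation itself can be solved for much more general data. DiPerna and Lions \cite{DL} need only finite mass, second moments and entropy. Toscani \cite{To} obtained global well-posedness for data that are small in $L^\infty$ with the weight $\langle x\rangle^p\langle v\rangle^q$, where $p>1$ and $q>3$. Ampatzoglou, Miller, Pavlovi\'c and Taskovi\'c \cite{AMPT} established global well-posedness of the hierarchy in the same range, and asked whether the equation can be derived from particles in polynomially weighted spaces.

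We prove that propagation of chaos fails in the class of DiPerna and Lions, and that it fails near vacuum for every $q<3$, even locally in time. To our knowledge this is the first example in which hard spheres, started from the standard chaotic state, do not obey a law of large numbers. The classical obstructions are of a different kind. They involve correlated initial states, obtained by time reversal \cite{La,BGSS}, or discrete velocities \cite{Uc}, and what fails in them is the Boltzmann equation rather than determinism.

The closest earlier work is the recent construction \cite{OA} of two solutions of the periodic hard sphere Boltzmann equation with the same unbounded datum. There, cold expanding jets at infinitely many scales amplify a vanishing seed, which is added to the approximating data, through a branching process. Our amplifier is built on the same principle, but we use no result of \cite{OA}. Nonuniqueness for the equation does not decide whether the particles select one solution. For particles, the seed has to be produced by the gas itself, and it has to be followed through an unbounded number of generations of collisions.

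The survival of microscopic randomness at macroscopic scales is called spontaneous stochasticity. It was anticipated by Lorenz \cite{Lo}. See \cite{BMEG} for the role of thermal noise in turbulence, and \cite{MR} for a rigorous toy model.

\subsection*{The proof in a nutshell}
The proof has two parts.

\subsubsection*{(i) An amplifier with infinitely many stages}
The datum is a sum of cold clouds which never meet under free transport. Stage $k$ consists of a dense, slow \emph{reservoir} and a thin, fast \emph{beam}. A fast particle entering the reservoir shares its energy among many others, as in the displacement cascades of Kinchin and Pease \cite{KP}. Some of these drift into the path of the beam. They are struck, and the resulting fast particles enter the larger reservoir of stage $k-1$. The avalanche is started by \emph{triggers}. These are pairs of tiny clouds that pass so close to each other that spheres of a certain diameter $\eps_k$ collide across the gap, while much smaller spheres do not.

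\subsubsection*{(ii) Control of the true dynamics}
The avalanche ends up involving a positive fraction of the gas, so recollisions do occur, and their effect is amplified too. A switching argument shows that most of the avalanche follows a branching process. For the remainder we use only conservation of energy, and we never estimate multiple recollisions. This suffices because the amplifier is nearly as efficient as conservation of energy permits. At stage $k$, the remainder can gain only a factor $e^{Ck^{5/2}}$ on the branching process, whereas the fraction of the energy passed to it is $e^{-ck^4}$.

\subsection*{Future directions}
Our theorem concerns a sequence of diameters, and it does not address the range $q\geq3$. We do not prove that the limit points are mixtures of solutions of the Boltzmann equation. If they are, they solve the hierarchy with a Hewitt-Savage measure which is a Dirac mass initially and ceases to be one at arbitrarily small times.

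\subsection*{Organization of the paper}
The particle system and the main results are presented in Section \ref{sec:main}. In Section \ref{sec:datum} we build the datum and study the branching process. In Section \ref{sec:true} we compare this process with the hard sphere dynamics and prove the theorem. Two technical lemmas are proved in the Appendix.

\section{Notation and main results}\label{sec:main}

\subsection{The hard sphere system}
A configuration is a finite set $\omega\subset\R^3\times\R^3$. It is \emph{non-overlapping} if its positions are at mutual distance greater than $\eps$. The spheres move freely between collisions. When $(x,v)$ meets $(x+\eps n,v_*)$, with $n\in\mathbb S^2$ and $(v-v_*)\cdot n>0$, their velocities become
\begin{equation}\label{coll}
v'=v-((v-v_*)\cdot n)n,\qquad v_*'=v_*+((v-v_*)\cdot n)n.
\end{equation}
For almost every non-overlapping configuration this defines a measure preserving flow, with only binary collisions and finitely many of them in bounded time \cite{Al}. We ignore null sets throughout. \emph{Energy} means the sum of the squared speeds.

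We will use two standard consequences of \eqref{coll}.
\begin{itemize}
\item[(S)] The image of $((v-v_*)\cdot n)_+dn$ under either $v'$ or $v'_*$ is $\pi|v-v_*|$ times the uniform probability on the sphere with diameter $[v,v_*]$. By Archimedes' theorem, it gives mass at most $2\pi\delta$ to the $\delta$-neighborhood of any straight line.
\item[(C)] The image of $\1_{|v_*|\le R}((v-v_*)\cdot n)_+\,dn\,dv_*$ under either $v'$ or $v_*'$ has density at most $\pi R^2/|\cdot-\,v|$.
\end{itemize}
For (C), write $v'=v-sn$, so that $dv'=s^2ds\,dn$, and integrate the components of $v_*$ orthogonal to $n$. The case of $v_*'$ follows from (S).

Given $0\le f_0\in L^1$, let $m=\eps^{-2}f_0\,dx\,dv$, and write $m(dS)=\sum_{j\ge0}m^{\otimes j}/j!$ for the induced measure on finite sets. The initial law $\P_\eps$ is the grand canonical one, as in \cite{DHM,Qi}. It is the restriction of $m(d\omega)$ to non-overlapping configurations, normalized to be a probability. Expanding both sides gives the Georgii-Nguyen-Zessin identity \cite{NZ}: for $\Psi\ge0$,
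\begin{equation}\label{GNZ}
\E\sum_{S\subset\omega}\Psi(S,\omega\setminus S)=\E\int \Psi(S,\omega)\,\1_{\{\omega\cup S\text{ non-overlapping}\}}\,m(dS).
\end{equation}
For a function $\phi$ of the velocity, we set
\[
\pi^\eps_t(\phi)=\eps^2\sum_j\phi(v_j(t)).
\]
The correlation function $f^{(k)}_\eps(t)$ is $\eps^{2k}$ times the mean density of ordered $k$-tuples of distinct particles at time $t$.

\subsection{Main results}
We use the norm of \cite{To,AMPT},
\[
\|f\|_{p,q}=\sup_{x,v}\,\langle x\rangle^p\langle v\rangle^q|f(x,v)|,\qquad \langle y\rangle=\sqrt{1+|y|^2}.
\]

\begin{theorem}\label{main}
Let $p\ge0$, $0\le q<3$ and $\delta>0$. There exist a probability density $f_0\in C^\infty(\R^3\times\R^3)$, compactly supported in $x$, with
\[
\|f_0\|_{p,q}\le\delta,\qquad \int f_0|\log f_0|\,dx\,dv<\infty,
\]
and a sequence of diameters $\eps\to0$, such that the following holds. For every $T_*>0$ there are a nonempty open interval $I\subset(0,T_*)$ and a function $\phi\in C_c^\infty(\R^3)$ such that, for all sufficiently small $\eps$ in the sequence,
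\begin{equation}\label{anti}
\P_\eps\big(|\pi_t^\eps(\phi)-a|\ge1\big)\ge\frac1{10},\qquad\forall\,t\in I,\quad\forall\,a\in\R.
\end{equation}
If $q<2$, then $f_0$ can be chosen so that also $\int|v|^2f_0\,dx\,dv<\infty$.
\end{theorem}

\begin{corollary}\label{cor}
For this datum, $0\le f_\eps^{(k)}(0)\le f_0^{\otimes k}$ and $f_\eps^{(k)}(0)\to f_0^{\otimes k}$ in $L^1$ for every $k$. However, for $t\in I$ and along the sequence,
\[
\liminf_{\eps\to0}\int\big(f^{(2)}_\eps(t)-f^{(1)}_\eps(t)\otimes f^{(1)}_\eps(t)\big)\,\phi(v_1)\phi(v_2)\ge\frac1{10}.
\]
\end{corollary}

\begin{proof}
By \eqref{GNZ}, $f_\eps^{(k)}(0)$ is $f_0^{\otimes k}$ times the probability that the $k$ points can be added without overlap. The probability of finding a particle within $\eps$ of $x$ is at most $\eps^{-2}\int_{|x'-x|\le\eps}\int f_0\,dv\,dx'$. This tends to zero for a.e.\ $x$, by Lebesgue's differentiation theorem, which proves the first claim. The integral in the second claim is the variance of $\pi_t^\eps(\phi)$, up to $O(\eps^2)$.
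\end{proof}

\begin{remark}
Although $f_0$ is smooth and small, its spatial density $\int f_0\,dv$ is unbounded near the origin. This cannot happen when $q>3$.
\end{remark}

\section{Construction of the initial datum}\label{sec:datum}

In this section we construct a function $F$, of which $f_0$ is a rescaling, and a branching process that models the avalanche. The main conclusion is Proposition \ref{random}, which says that this process does not concentrate.

\subsection{Scales and clouds}
Fix $0<\gamma\le1/100$ and $\beta\ge1-\gamma/4$ such that
\begin{equation}\label{qcond}
q<3-1/\beta-6\gamma.
\end{equation}
If $q<2$, we take $\beta=1-\gamma/4$. Next we choose, in this order, a large integer $K$ (in Lemma \ref{spont}), a small $\vartheta>0$, a large $C_0$ and a large integer $k_*$. Constants $C,c>0$ never depend on $k_*$, on the stage $k$ or on $\eps$, and those that determine $C_0$ do not depend on $C_0$. For $k\ge k_*$ define
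\begin{gather*}
r_k=e^{-k^5},\qquad u_k=r_k^{-\beta},\qquad E_k=r_k^\gamma,\qquad G_k=E_k/E_{k+1},\qquad A_k=k^{5/2},\\
\ell_k=G_kr_k,\qquad U_k=G_k^3u_k,\qquad t_k=\ell_k/u_k,\qquad \sigma_k=G_k^{-2}t_k,\qquad s_k=t_k+2\sigma_k,\\
\eta_k=\frac{E_k}{(r_ku_k)^2},\qquad\kappa_k=\eta_k^\gamma,\qquad g_k=G_k\frac{U_{k+1}^2}{U_k^2},\qquad L_k=e^{C_0A_k},\qquad\Lambda_k=\prod_{j=k_*}^kL_j .
\end{gather*}
Stage $k$ operates during $[s_{k+1},s_k]$, so the index \emph{decreases} as time increases. It is designed to raise the energy of the avalanche from about $\eps^{-2}E_{k+1}$ to about $\eps^{-2}E_k$.

Three orders of magnitude occur:
\begin{equation}\label{sizes}
\log\Lambda_k\le Ck^{7/2},\qquad\log G_k\sim5\gamma k^4,\qquad u_k^{-2}\le\eta_k\le e^{-\gamma k^5/2}.
\end{equation}
Also $r_k/r_{k+1}\ge G_k^{100}$ and $u_{k+1}/u_k\ge G_k^{99}$. When stage $k$ is under discussion, $X\la Y$ means $X\le e^{Ck^4}Y$.

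Fix a smooth $0\le\chi\le1$ on $\R^3$, supported in the unit ball and equal to $1$ on the ball of radius $1/2$. A \emph{cloud} is a function
\[
\rho\,w^{-3}\chi\Big(\frac{x-X}{r}\Big)\chi\Big(\frac{v-V\e_1-(x-X)/T}{w}\Big),\qquad w=\kappa r/T.
\]
It moves with velocity $V\e_1$ and expands with speed $r/T$. Its comoving coordinates are
\begin{equation}\label{comoving}
y=\frac{x-X-tV\e_1}{1+t/T},\qquad\xi=(1+t/T)(v-V\e_1-y/T).
\end{equation}
In free flight $\xi$ is constant and $\dot y=(1+t/T)^{-2}\xi$. Stage $k$ is made of the following clouds.
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|cccccc}
 &X&V&r&r/T&\kappa&\rho r\\\hline
\text{reservoir}&10r_k(\e_1+\e_2)&G_k^{-2}u_k&r_k&\vartheta V&\kappa_k&A_k\\
\text{beam}&10\ell_k\e_3-U_kt_k\e_1&U_k&\ell_k&u_k&\kappa_k&G_k^{-5}\\
\text{slow trigger}&\alpha&10U_k&\vartheta\eps_k&\vartheta U_k&\vartheta&\\
\text{fast trigger}&\alpha-\eps_k(2\e_1+\e_2/\sqrt2)&U_k/\vartheta&\vartheta\eps_k&\vartheta U_k&\vartheta&
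\end{array}
\]

Triggers are present only for $k$ in a sparse infinite set $\mathcal K$. They depend on two numbers $\eps_k,\mu_k$, which are chosen in Subsection \ref{ss:tune} and satisfy
\begin{equation}\label{range}
G_k^{-4}\le\frac{\eps_k}{\eta_k^{1/2}r_k}\le1,\qquad1\le\mu_k\le G_k.
\end{equation}
There is one slow and one fast trigger for each \emph{site} $\alpha$. The sites are the points of a square lattice of mesh $d_k=\eps_k/\kappa_k$ in the plane $x_1=0$ that lie within $\kappa_k^2r_k$ of $-10\ell_k\e_3$. Let $M_k$ be their number, and set
\[
\mathsf p_k=(\mu_k/M_k)^{1/2}\la\kappa_k^{-3}\eps_k/r_k\le\eta_k^{0.47}.
\]
The density $\rho$ of a trigger is fixed by requiring its mass to be $\eps_k^2\mathsf p_k/(1-\mathsf p_k)$. Thus $\rho r\le C\mathsf p_k$.

The slow triggers of one stage form a \emph{swarm}, and so do the fast ones. A \emph{body} $b$ is a reservoir, a beam or a swarm, and $V_b$ denotes its speed. We associate to it a ball $B_b(t)$ and a density $\rho_b(t)$. For a single cloud these are
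\[
B_b(t)=B\big(X+tV\e_1,\,2r(1+t/T)\big),\qquad\rho_b(t)=\rho(1+t/T)^{-3}.
\]
For a swarm they are
\[
B_b(t)=B\big(-10\ell_k\e_3+tV_b\e_1,\,2\kappa_k^2r_k+2\vartheta U_kt\big),\qquad
\rho_b(t)=\mathsf p_k\eps_k^2\,\frac{\min\{M_k,(1+U_kt/d_k)^2\}}{(\eps_k+U_kt)^3}.
\]
The sum of the corresponding functions $\rho\1_B$ over the clouds of the swarm is then at most $C\rho_b\1_{B_b}$. Direct integration gives, for a swarm,
\begin{equation}\label{swarm}
t\rho_b(t)V_b+\int_0^\infty\rho_bV_b\,dt\le C\mathsf p_k,\qquad\int_{d_k/U_k}^\infty\rho_bV_b\,dt\le Ck^5\mathsf p_k\kappa_k^2 .
\end{equation}

\subsection{A priori estimates}
We first check that the bodies stay apart. We then bound the rate at which an arbitrary group of particles can draw energy from them.

\begin{lemma}\label{sep}
Let $b,b'$ be bodies with $V_b>V_{b'}$, other than the two swarms of one stage, and let $j$ be the stage of $b'$. For all $t\ge0$,
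\[
\dist(B_b(t),B_{b'}(t))\ge c\begin{cases}r_j+V_bt&\text{if the stages differ},\\ \ell_j+V_bt&\text{if $b$ is a swarm of stage $j$},\\ \ell_j+U_j|t-t_j|&\text{if $b$ is the beam of stage $j$}.\end{cases}
\]
\end{lemma}

\begin{proof}
Write $x^\perp=(x_2,x_3)$. If the stages differ, then $V_{b'}\le\vartheta V_b$, and
\begin{equation}\label{where}
|x-tV_b\e_1|\le r_j+3\vartheta V_bt\ \text{ on }B_b(t),\qquad
|x^\perp|\ge8r_j-3\vartheta V_{b'}t,\ \ x_1\le12r_j+2V_{b'}t\ \text{ on }B_{b'}(t).
\end{equation}
For $V_bt\le30r_j$ the values of $|x^\perp|$ on the two balls differ by at least $6r_j$. For $V_bt\ge30r_j$ the values of $x_1$ differ by at least $V_bt/2$. In the other two cases, the table shows that the distance between the centers is at least a constant times the stated quantity, and that it is at least twice the sum of the radii.
\end{proof}

Define
\[
a(t)=\sum_b\rho_b(t)V_b,\qquad\Gamma(t)=\sum_k\frac{G_k\ell_kU_k}{(\ell_k+U_k|t-t_k|)^2}\1_{|t-t_k|\le t_k/2}.
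\]
A reservoir or beam of stage $j$ contributes at most $CA_jT^{-1}(1+t/T)^{-3}$ to $a$, where $t_j\le T\le CG_jt_j$. These times decrease faster than geometrically. Hence, using \eqref{swarm}, we have on $[s_{k+1},s_k]$
\begin{equation}\label{rates}
ta(t)+\int a\le CA_k,\qquad\int\Gamma\le CG_k,\qquad\int\Gamma\,\1_{|t-t_k|>\sigma_k}\le C.
\end{equation}

\begin{lemma}\label{flux}
Consider finitely many points $(x_j,v_j)$, each labeled by a body $b(j)$, such that
\[
\sum_j\big(|v_j|^2+V_{b(j)}^2\big)\le H,\qquad\sum_j\dist(x_j,B_{b(j)}(t))^2\le t^2\bar H.
\]
Then
\[
\Phi:=\sum_b\rho_b(t)V_b^2\sum_{j:\,x_j\in B_b(t)}(|v_j|+V_b)\le Ca(t)(H+\bar H)+C\Gamma(t)\bar H.
\]
The last term can be dropped if we omit from $\Phi$ the pairs $(b,j)$ in which $b$ is a beam and $|v_j|\le V_b/100$.
\end{lemma}

\begin{proof}
If $n_b$ of the points lie in $B_b(t)$, the inner sum is at most $2V_bn_b+H/V_b$. At most $CH/V_b^2$ points have $V_{b(j)}\ge\vartheta V_b$. By Lemma \ref{sep}, at most $C\bar H/V_b^2$ other points lie in $B_b(t)$, unless $b$ is the beam of some stage $k$ and $|t-t_k|\le t_k/2$. In that case their number is at most $Ct_k^2\bar H(\ell_k+U_k|t-t_k|)^{-2}$. This produces the term $\Gamma\bar H$, because $\rho_bU_k^3t_k^2\le G_k\ell_kU_k$. Finally, the points with $|v_j|>V_b/100$ contribute at most $CH/V_b$ to the inner sum.
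\end{proof}

The large coefficient $\Gamma$ will multiply only a time average of the energy. This is why the gain below is $G_k$ and not $e^{G_k}$. We write $\bar h(t)=t^{-1}\int_0^th$.

\begin{lemma}\label{gronwall}
Let $h\geq0$ be finite and nondecreasing on $[0,s_k]$, and suppose that
\[
h(t)\le h_0+C\int_{s_{k+1}}^t(ah+\Gamma\bar h),\qquad t\in[s_{k+1},s_k].
\]
Then
\[
h(s_k)\le e^{CA_k}G_kh_0,\qquad\int_{s_{k+1}}^{s_k}\big(ah+\1_{|t-t_k|>\sigma_k}\Gamma\bar h\big)\le e^{CA_k}h_0 .
\]
\end{lemma}

\begin{proof}
Since $\bar h\le h$, Gr\"onwall's inequality and \eqref{rates} give $h(t_k-\sigma_k)\le e^{CA_k}h_0$. The remaining interval has length $3G_k^{-2}t_k$. On it, $\int a\le CA_kG_k^{-2}$ and $\bar h\le e^{CA_k}h_0+4G_k^{-2}h(s_k)$. Therefore
\[
h(s_k)\le e^{CA_k}G_kh_0+C(A_kG_k^{-2}+G_k^{-1})h(s_k).
\]
We absorb the last term to get the first bound. It follows that $\bar h\le e^{CA_k}h_0$ throughout, and the second bound follows from \eqref{rates}.
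\end{proof}

\subsection{The ideal shower}
Let $J=\lceil\beta\rceil+2$. The \emph{background} of stage $k$ consists of the reservoirs and beams of the stages $k-J<j\le k+1$. We denote its freely transported density by $F_k(t,x,v)$. Put $\mathbf d=(\e_1+\e_2)/\sqrt2$.

A \emph{seed of stage $k$} is a pair of particles at time $s_k$ with $|v|\le2U_k/\vartheta$ and $|x|\le3U_ks_k/\vartheta$. It is \emph{useful} if one of its velocities has modulus at least $U_k/2$ and makes an angle at most $10^{-3}$ with $\mathbf d$.

\begin{definition}\label{shower}
The \emph{ideal shower} of a seed of stage $k+1$ is the following branching process on $[s_{k+1},s_k]$. Its members, initially the two given particles, move freely. A member $(x,v)$ collides at rate
\[
F_k(t,x,v_*)((v-v_*)\cdot n)_+\,dn\,dv_*.
\]
It then takes the velocity $v'$, and a new member $(x,v_*')$ is added. The \emph{record} of the shower lists, for each collision, the time, the member involved and $(n,v_*)$. Its law is denoted by $Q$.

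A \emph{strike} is a collision, at a time $|t-t_k|\le\sigma_k$, between a member of speed at most $U_k/100$ (the \emph{target}) and a particle of beam $k$ (the \emph{projectile}). If neither collides again before $s_k$, they form a seed of stage $k$, called a \emph{child}.
\end{definition}

Let $\mathsf n$ be the number of children and $\mathsf n^u$ the number of useful ones. Let $\mathcal H$ be the energy of the shower at time $s_k$. The \emph{waste} $W$ is $\mathcal H$ minus the incoming energy of the projectiles of the children.

\begin{proposition}\label{ideal}
If $C_0$ is large enough, then for every seed of stage $k+1$:
\begin{itemize}
\item[(i)] $\|\mathcal H\|_{L^2}\le L_kG_kU_{k+1}^2$ and $\|\mathsf n\|_{L^2}\le L_kg_k$;
\item[(ii)] $\E W\le L_kU_{k+1}^2$;
\item[(iii)] $\E\mathsf n^u\ge c\,\E\mathsf n$;
\item[(iv)] $\E\mathsf n^u\ge g_k/L_k$ if the seed is useful.
\end{itemize}
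\end{proposition}

Part (iv) relies on the following lemma, proved in the Appendix.

\begin{lemma}\label{yield}
The expected number of strikes in the ideal shower of a useful seed is at least $e^{-CA_k}g_k$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{ideal}]
Let $H(t)$ be $U_{k+1}^2$ plus the energy at time $\max(t,s_{k+1})$. Label each added member by the body it came from. It is born in the ball of that body, so its distance from this ball is at most the integral of $|v_j-V_{b(j)}\e_1|$ since its birth. By the Cauchy-Schwarz inequality, Lemma \ref{flux} applies to the added members, with $CH(t)$ and $C\bar H(t)$. The two initial members contribute at most $CaH$ to the sum over the background, since there $V_b\le U_{k+1}$.

Hence $H$ increases at conditional mean rate at most $C(aH+\Gamma\bar H)$, by jumps of size at most $4H$. Consequently $h=\|H\|_{L^2}$ satisfies $(h^2)'\le Ch(ah+\Gamma\bar h)$. We apply Lemma \ref{gronwall} with $h_0\le CU_{k+1}^2$, first to the process stopped at a high level of energy. Since every collision adds an energy bounded from below, there is no explosion. This proves (i), because $\mathsf n\le C\mathcal H/U_k^2$.

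We claim that, given the past and $v_*$, a strike fails to produce a child with probability at most $CA_k/G_k$. Both outgoing speeds are at most $2U_k$, and the remaining time is at most $3\sigma_k$. By \eqref{rates}, the bodies with $V_b\ge U_k$ contribute at most $CA_kG_k^{-2}$. Those of stage less than $k$ contribute at most $CA_kU_k\sigma_k/r_{k-1}\le G_k^{-1}$. Reservoir $k$ lies in $\{|x|\le20r_k\}$, while the strike occurs in $\{|x|\ge5\ell_k\}$. To reach the reservoir, an outgoing velocity must therefore lie within $CU_k/G_k$ of a given line. By (S) this has probability at most $C/G_k$, which proves the claim.

The waste consists of the initial energy, the energy brought by collisions other than strikes, and the energy brought by failed strikes. The second part has mean at most $e^{CA_k}U_{k+1}^2$, by the last assertions of Lemmas \ref{flux} and \ref{gronwall}. The third has mean at most $CA_kG_k^{-1}\E\mathcal H$. This proves (ii).

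At a strike, the sphere with diameter $[v,v_*]$ meets the ray $\R_+\mathbf d$ at a point of modulus greater than $0.6\,U_k$. By (S) and the claim, each strike produces a useful child with conditional probability at least $c$. This proves (iii) and, with Lemma \ref{yield}, also (iv).
\end{proof}

\subsection{Choice of the triggers}\label{ss:tune}
Suppose that the two triggers of a site of stage $k_0$ each contain one sphere of diameter $\eps_{k_0}$, drawn independently from the normalized clouds. These spheres collide before time $2\vartheta\eps_{k_0}/U_{k_0}$, with line of centers $\mathbf d+O(\vartheta)$. The outgoing velocities are
\begin{equation}\label{out}
\frac{U_{k_0}}{2\vartheta}\big(\e_1\pm\e_2+O(\vartheta)\big).
\end{equation}
By (C), each has density at most $CU_{k_0}^{-3}$. By scaling, their joint law does not depend on $\eps_{k_0}$, on $\mu_{k_0}$ or on the site. A \emph{root} is the random useful seed with these velocities $v$ and with positions $-10\ell_{k_0}\e_3+s_{k_0}v$.

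Starting from a root, give each seed an independent ideal shower, down to stage $k_*$. Let $\mathsf Z$ be the resulting number of seeds of stage $k_*$. With $\Pi=\prod_{k=k_*}^{k_0-1}g_k$ and $\Lambda=\Lambda_{k_0}$, Proposition \ref{ideal} and Minkowski's inequality give
\[
\E\mathsf Z\ge\Pi/\Lambda,\qquad\|\mathsf Z\|_{L^2}\le\Lambda\Pi.
\]
We need nothing more about the law of $\mathsf Z$, thanks to the following choice. Let $N$ maximize $s^{1/2}\P(\mathsf Z\ge s)$ over $s>0$, and define
\begin{equation}\label{tuning}
\mu_{k_0}=\frac1{\P(\mathsf Z\ge N)},\qquad\eps_{k_0}^2=\frac{E_{k_*}}{NU_{k_*}^2},\qquad N_k=\frac{E_k}{\eps_{k_0}^2U_k^2},\qquad\bar N_k=\Lambda_k^{22}N_k .
\end{equation}
Thus $N_{k_*}=N$ and $N_k=g_kN_{k+1}$.

The Paley-Zygmund inequality gives $\P(\mathsf Z\ge\Pi/2\Lambda)\ge\frac14\Lambda^{-4}$, so $N^{1/2}/\mu_{k_0}\ge\Pi^{1/2}\Lambda^{-5}$. Markov's inequality gives $N/\mu_{k_0}\le\Lambda\Pi$. Hence
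\begin{equation}\label{Nbounds}
\Lambda^{-10}\le N_{k_0}=N/\Pi\le\Lambda^{12},\qquad1\le\mu_{k_0}\le\Lambda^{11},\qquad\bar N_k\ge\bar N_{k_0}\ge\Lambda^{12}\quad(k\le k_0).
\end{equation}
In particular \eqref{range} holds. We take $\mathcal K\subset(k_*,\infty)$ so sparse that
\begin{equation}\label{sparse}
s_{k'}<\eps_k/U_k,\qquad r_{k'}\le\vartheta\eps_k/k,\qquad\text{whenever }k<k'\text{ belong to }\mathcal K.
\end{equation}

Let $F$ be the sum of all the clouds. The sum is locally finite in $v$, so $F$ is smooth, and its support is bounded in $x$. Stage $k$ has mass $\la r_k^2$. On its support, $|v|\la u_k$ and
\begin{equation}\label{sup}
F\la\kappa_k^{-3}r_k^{-1}u_k^{-3}\le u_k^{-3+1/\beta+6\gamma}.
\end{equation}
Thus $\|F\|_{p,q}<\infty$ by \eqref{qcond}. The absolute entropy of stage $k$ is at most $Ck^5$ times its mass, so it is summable. The energy of stage $k$ is $\la r_k^{2-2\beta}$, which is summable when $\beta<1$.

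The particle system is invariant under the scaling
\[
F\mapsto\lambda^{-1}\zeta^{-3}F(x/\lambda,v/\zeta),\qquad\eps\mapsto\lambda\eps,\qquad t\mapsto\lambda t/\zeta.
\]
The mass is multiplied by $\lambda^2$. For fixed $\lambda$, the weighted norm is $O(\zeta^{q-3})$ as $\zeta\to\infty$. We can therefore make the mass equal to $1$ and the norm at most $\delta$. \emph{It remains to prove \eqref{anti} for $f_0=F$ and $\eps=\eps_{k_0}$, as $k_0\to\infty$ in $\mathcal K$.} The notation $o(1)$ refers to this limit.

\subsection{Randomness of the ideal genealogy}
The \emph{ideal genealogy} starts from a Poisson number, of mean $\mu_{k_0}$, of independent roots. Let $Z_k$ be its number of seeds of stage $k$, and $Z_k^u$ the number of useful ones.

Fix a smooth $0\le\phi_0\le1$, supported in the velocities with $\frac14\le|v|\le4$ that make an angle at most $\frac1{10}$ with $\mathbf d$. We require $\phi_0=1$ when $\frac12\le|v|\le2$ and the angle is at most $10^{-3}$. Put $\phi_k(v)=\phi_0(v/U_k)$, and let $\Sigma_k$ be the sum of $\phi_k$ over the particles of the seeds of stage $k$.

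\begin{proposition}\label{random}
Let $\mathcal G=\{Z_j\le\bar N_j/2\text{ for all }k_*\le j\le k_0\}$, and fix $k\ge k_*$. If $k_0$ is large, there is a number $b$ such that
\[
\P(\mathcal G,\ \Sigma_k\le b)\ge0.15,\qquad\P(\mathcal G,\ \Sigma_k\ge b+cN_k/\Lambda_k)\ge0.15 .
\]
\end{proposition}

\begin{proof}
We first show that $\P(\mathcal G)\ge0.97$. By the choice of $N$, we have $\mu_{k_0}\P(\mathsf Z\ge s)\le(N/s)^{1/2}$ for all $s$. Hence
\[
\P(Z_{k_*}\ge10^4N)\le\frac{\mu_{k_0}\E\min(\mathsf Z,10^4N)}{10^4N}\le0.02.
\]
By \eqref{Nbounds}, $\P(Z_{k_0}>\bar N_{k_0}/2)=o(1)$. Given stage $j+1$, both $Z_j$ and $Z_j^u$ are sums of independent variables with second moments at most $(L_jg_j)^2$. Also $\bar N_j=L_{j+1}^{-22}g_j\bar N_{j+1}$. By Chebyshev's inequality and parts (iii), (iv) of Proposition \ref{ideal}, there is $c_1>0$ such that each of the implications
\[
Z_{j+1}\le\bar N_{j+1},\ Z_j>\bar N_j/2\ \Longrightarrow\ Z_j^u\ge c_1\bar N_j,\qquad\quad
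Z_{j+1}^u\ge c_1\bar N_{j+1}\ \Longrightarrow\ Z_j^u\ge c_1\bar N_j
\]
fails with probability at most $CL_{j+1}^{46}/\bar N_{j+1}$. These probabilities sum to $o(1)$, by \eqref{Nbounds}. When all the implications hold, the failure of $\mathcal G$ at a stage $j<k_0$ forces $Z_{k_*}\ge c_1\bar N_{k_*}>10^4N$. So $\P(\mathcal G)\ge0.98-o(1)$.

Call a root \emph{prolific} if it has at least $N$ descendants of stage $k_*$. We claim that on $\mathcal G$, outside an event of probability $o(1)$, every prolific root contributes at least $cN_k/\Lambda_k$ to $\Sigma_k$.

Condition on the genealogy down to stage $k+1$. For the $i$-th root, let $\mathsf Z_i$ count its descendants of stage $k_*$, and let $\mathsf U_i$ count its useful descendants of stage $k$. By parts (i) and (iii) of Proposition \ref{ideal}, the conditional mean of $\mathsf Z_i$ is at most $C\Lambda_kN/N_k$ times that of $\mathsf U_i$. The ratios $N_k/N$ and $\bar N_{k+1}/N$ do not depend on $k_0$, while $N\to\infty$. If $Z_{k+1}\le\bar N_{k+1}$, the conditional variances of all the $\mathsf Z_i$ and $\mathsf U_i$ add up to $O(N)$. So, with probability $1-o(1)$, all these variables are within $N^{3/4}$ of their conditional means. The claim follows, since each useful seed contributes at least $1$ to $\Sigma_k$.

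The number of prolific roots is Poisson with mean $1$, and it is independent of the contribution of the other roots to $\Sigma_k$. Let $b$ be a median of that contribution. Both probabilities in the statement are then at least $\frac1{2e}-0.03-o(1)$.
\end{proof}

\section{Comparison of the hard sphere dynamics with the ideal genealogy}\label{sec:true}

We now show that the true avalanche follows the ideal genealogy on the event $\mathcal G$. After some estimates on the undisturbed clouds, the proof uses two ingredients:
\begin{itemize}
\item[(i)] an energy estimate for the particles that we do not follow, Proposition \ref{energy};
\item[(ii)] a switching argument for those that we do follow, Proposition \ref{switch}.
\end{itemize}

Throughout this section $\eps=\eps_{k_0}$. We delete from $F$ the swarms of stage greater than $k_0$, and all the stages with $r_j<\eps G_j^{-1/2}$. By \eqref{sparse} and the table, the deleted mass is $o(\eps^2)$. By \eqref{GNZ}, this changes $\P_\eps$ by $o(1)$ in total variation. For the remaining bodies, all the distances in Lemma \ref{sep} exceed $\eps$.

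\subsection{Cold particles}
The \emph{cluster} of a particle at time $t$ is its connected component in the graph of the collisions during $[0,t]$. A cluster, and each of its particles, is \emph{cold} if it has at most $K$ particles, all from the same cloud. Otherwise it is \emph{active}. A cluster at time $t$ can be removed from $\omega$ without changing any other trajectory up to time $t$.

\begin{lemma}\label{cluster}
Fix a cloud, $t>0$ and $1\le j\le2K$, and put $\theta=\rho w\min(t,T)$. Restrict $m(dS)$ to the non-overlapping sets of $j$ points of the cloud which, evolving alone, form one cluster at time $t$. Then, at every time $s\geq0$:
\begin{itemize}
\item[(i)] their particles satisfy $|x-X-sV\e_1|\le\frac32r(1+s/T)$ and $|v-V\e_1|\le2r/T$;
\item[(ii)] the spatial density of their particles is at most $C\eps^{-2}\rho(1+s/T)^{-3}\theta^{j-1}$.
\end{itemize}
Moreover, those sets that ever come within $\eps$ of the free flight of a given point of the cloud have measure at most $C\rho(wT+\eps)\theta^{j-1}$.
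\end{lemma}

\begin{proof}
We use the coordinates \eqref{comoving}. At a collision, $\sum|\xi_i|^2$ changes by
\[
-2\eps T^{-1}(1+s/T)\,(v-v_*)\cdot n<0;
\]
this is Illner's inequality \cite{Il}. Hence $|\xi_i|\le\sqrt j\,w$ and $|y_i|\le r+\sqrt j\,wT$. Since $\sqrt{2K}\kappa\le\frac12$, we obtain (i).

Bound the cloud by $\rho w^{-3}\1_{|\xi|\le w}$. This function and the dynamics are both invariant under translations of $y$, which are Galilean transformations. So the corresponding density in $y$ of the particles of the sets under consideration is a number $\nu_j$, independent of $y$ and $s$. We have $\nu_1\le C\eps^{-2}\rho$.

A set forming one cluster at time $t$ arises from a collision between two smaller clusters, which evolved separately until then. In the variable $y$, the diameter of the spheres is at most $\eps$ and decreases, and the speeds are at most $Cw(1+s/T)^{-2}$. Integrating the flux through the contact sphere up to time $t$ gives
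\[
\nu_j\le C\eps^2w\min(t,T)\sum_{0<i<j}\nu_i\nu_{j-i}.
\]
Part (ii) follows by induction. The last assertion follows from the same flux bound, together with the bound $C\eps^3\nu_j$ for an initial overlap.
\end{proof}

For $s\ge s_{k_0}$, every remaining cloud has $r(1+s/T)\ge2\eps$. So Lemma \ref{cluster} has the following consequence. During a time interval after $s_{k_0}$, the $m$-measure of the cold clusters of a body $b$ that collide with a sphere following a given path $x(s)$ is at most
\begin{equation}\label{hit}
C\int\rho_b(s)\,(|\dot x(s)|+V_b)\,\1_{x(s)\in B_b(s)}\,ds.
\end{equation}
For clusters of at least two particles there is an additional factor $\rho wT=\kappa\rho r$.

Call a collision between two cold clusters \emph{spontaneous} if it produces an active cluster, unless it is the collision between the two triggers of a site of stage $k_0$. In a stage $j\in\mathcal K$, the fast swarm is more than $\eps$ ahead of the slow one from time $4\vartheta\eps_j/U_j$ on. Until then, only the two triggers of one site come close, and their distance stays above $\eps_j/2$. Together with Lemma \ref{sep}, this shows that a spontaneous collision takes place within one cloud or within one swarm.

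Let $\mathcal N_k$ be the total energy of all the pairs of subsets of $\omega$ which, evolving alone, would have a spontaneous collision before time $s_k$.

\begin{lemma}\label{spont}
If $K$ is large enough, then $\eps^2\E\mathcal N_k\le e^{-ck^5}E_k$ for $k_*\le k\le k_0$. The probability of a spontaneous collision before $s_{k_0}$ is $o(1)$.
\end{lemma}

\begin{proof}
Take $t=s_k$ in Lemma \ref{cluster}. For a cloud of stage $j$,
\[
\theta\le\min(e^{-cj^5},e^{Cj^5-k^5})\le e^{-c'(j^5+k^5)},
\]
and the mass and energy of stage $j$ are at most $e^{Cj^5}$. Here the constants depend only on $\beta$ and $\gamma$. A spontaneous collision within a cloud produces a cluster of more than $K$ and at most $2K$ particles. By Lemma \ref{cluster}, such clusters carry a factor $C\theta^K$ relative to the cloud. For large $K$, their expected number and energy are therefore at most $\eps^{-2}r_k^{2\beta+2}$. This is sufficient for both assertions.

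Two clouds of a swarm of stage $j$ cannot meet before time $d_j/U_j$. By the flux bound and \eqref{swarm}, the expected number of collisions between different clouds of the swarm is at most
\begin{equation}\label{inter}
C\eps^{-2}M_j\mathsf p_j\eps_j^2\cdot j^5\mathsf p_j\kappa_j^2=Cj^5\mu_j\kappa_j^2(\eps_j/\eps)^2.
\end{equation}
Their expected energy is thus at most $e^{Cj^4}\kappa_j^2\eps^{-2}E_j$. The sum over $j\ge k$ satisfies the required bound.

A stage $j<k$ contributes only if $s_k\ge d_j/U_j$. By \eqref{range}, this forces $k\le Cj$ and $\eta_j^{1/2}r_j\la r_k$. Then $\kappa_j^{1/2}E_j\la E_k$, and the required bound holds again. Finally, when $k=k_0$, only $j=k_0$ contributes, by \eqref{sparse}, and \eqref{inter} is $o(1)$.
\end{proof}

Let $\Omega_{k_0}$ be the event that, at time $s_{k_0}$, the active particles are exactly those of the doubly occupied sites of stage $k_0$, that each of them has collided only with its partner, and that there are at most $\bar N_{k_0}$ such sites. Let $\mathcal S_{k_0}$ be the list of these pairs. In each pair we call the slow particle the target and the fast one the projectile.

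\begin{lemma}\label{start}
We have $\P(\Omega_{k_0})=1-o(1)$. Up to $o(1)$ in total variation, the velocities of the pairs in $\mathcal S_{k_0}$ have the law of those of the roots of the ideal genealogy.
\end{lemma}

\begin{proof}
We drop the index $k_0$. Each trigger has diameter less than $\eps$, and is at distance more than $\eps$ from all other clouds. So the triggers are occupied independently, each by one particle with probability $\mathsf p$ and by none otherwise. The number of doubly occupied sites is binomial with mean $\mu$. Its law is within $\mathsf p^2$ of the Poisson law, and it is at most $\bar N$ with probability $1-o(1)$.

Let the sites evolve separately. After time $\eps/U$, each particle moves on a line that passes within $C\eps$ of its site, with a velocity of density at most $CU^{-3}$. So the probability that particles of two different sites ever touch is at most
\[
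C\sum_{\alpha\ne\alpha'}\mathsf p^2\eps^2|\alpha-\alpha'|^{-2}\le C\mu\kappa^2\log M=o(1).
\]

It remains to check that the outgoing particles meet no other body before $s_{k_0}$. By \eqref{out}, they stay in $\{|x^\perp|\ge\max(5\ell,|x_1|/2)\}$, and they have $x_3<0$ or $|x_2|>10\ell$. The reservoir and the higher stages lie in $\{|x^\perp|\le\ell+|x_1|/10\}$. The beam lies in $\{x_3\ge5\ell,\ |x_2|\le5\ell\}$. The lower stages are out of reach. Lemma \ref{spont} completes the proof.
\end{proof}

\subsection{Regular families and the energy estimate}
We define lists $\mathcal S_k$ of true seeds by downward induction.

\begin{definition}
The \emph{family} of a pair in $\mathcal S_{k+1}$ consists at time $s_{k+1}$ of that pair, and every particle that collides with a member joins it. The family is \emph{regular at time} $t\in[s_{k+1},s_k]$ if
\begin{itemize}
\item each collision of a member during $(s_{k+1},t]$ is with a background particle that has never collided before;
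\item its energy is at most $G_k^4U_{k+1}^2$.
\end{itemize}
A family that is regular at $s_k$ has a record, children and waste, as in Definition \ref{shower}. We let $\mathcal S_k$ be the list of the children of these families, ordered by the times of the strikes, and we put $\Omega_k=\Omega_{k+1}\cap\{\#\mathcal S_k\le\bar N_k\}$.
\end{definition}

Regular families are disjoint. Each has $\la1$ members, since every background particle has energy at least $e^{-Ck^4}u_k^2$. Their members satisfy $|x|\le G_k^2U_{k+1}t$. By \eqref{where}, they cannot meet a cold particle of a stage $j\ge k+2$. Up to time $s_k$, both they and the free flights of the background particles stay in
\[
\mathcal B=\{|x|\le r_{k-J}\},
\]
while the bodies of stage $j\le k-J$ stay at distance at least $r_{k-J}$ from $\mathcal B$.

Let $\mathcal W_k$ be the initial energy of all the particles active at $s_k$, except those that were activated by the collisions defining $\mathcal S_k$. Thus $\mathcal W_{k_0}=0$ on $\Omega_{k_0}$. Let $\mathcal J$ be $G_k^4U_{k+1}^2$ times the number of families of $\mathcal S_{k+1}$ that are not regular at $s_k$.

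For $i\le\#\mathcal S_{k+1}$, the $i$-th \emph{cavity system} is obtained by deleting the $i$-th pair of $\mathcal S_{k+1}$ at time $s_{k+1}$ and letting the other particles go on.

\begin{proposition}\label{energy}
If $C_0$ is large enough, then for $k_*\le k<k_0$,
\begin{equation}\label{en1}
\E[\mathcal W_k;\Omega_{k+1}]\le L_kG_k\,\E[\mathcal W_{k+1}+\mathcal J+\mathcal N_k;\Omega_{k+1}]+\E\Big[\sum W;\Omega_{k+1}\Big],
\end{equation}
where the sum is over the families that are regular at $s_k$. Moreover, let $\mathcal E^i$ be the initial energy of the particles active at time $s_k$ in the $i$-th cavity system, including the deleted pair. Then
\begin{equation}\label{en2}
\E[\mathcal E^i;\Omega_{k+1},\,i\le\#\mathcal S_{k+1}]\la\E[\mathcal W_{k+1}+\mathcal N_k;\Omega_{k+1}]+U_{k+1}^2\bar N_{k+1}.
\end{equation}
\end{proposition}

\begin{proof}
Let $t\in[s_{k+1},s_k]$. Call a particle \emph{stray} if it is active and is not a member of a regular family. The \emph{own energy} of a family is the initial energy of those members that were activated by the collision defining its seed, or later. Let $\mathcal E(t)$ be the initial energy of the active particles minus the own energies of the regular families. This function is nondecreasing, and
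\[
\mathcal E(s_{k+1})=\mathcal W_{k+1},\qquad\mathcal W_k\le\mathcal E(s_k)+\sum W.
\]
We extend it as a constant to earlier times.

Let $s\le t$ and $s'=\max(s,s_{k+1})$. The particles active at $s'$ form an isolated system on $[0,s']$, so their energy at time $s$ equals their initial energy. The members at time $s'$ of a regular family carry, at time $s$, at least their own energy. Subtracting the families that are still regular at $t$, we find that the particles which are stray at $t$ and active at $s$ satisfy
\begin{equation}\label{closure}
\sum|v_j(s)|^2\le\mathcal E(s)+\mathcal J,\qquad\sum|v_j(0)|^2\le\mathcal E(s)+\mathcal J.
\end{equation}
A particle lies in the ball of its body until it is activated. As in the proof of Proposition \ref{ideal}, Lemma \ref{flux} therefore applies to the stray particles, and gives
\[
\Phi\le Ca\,(\mathcal E+\mathcal J)+C\Gamma\,(\bar{\mathcal E}+\mathcal J).
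\]

The function $\mathcal E$ increases in three ways. Spontaneous collisions add at most $\mathcal N_k$. Families that cease to be regular add at most $2\mathcal J$, including the cold clusters that they may hit at that moment. Finally, a stray particle may hit a cold cluster $S$.

In the last case, removing $S$ preserves $\Omega_{k+1}$, as well as the stray particles and their trajectories up to the hit. We apply \eqref{GNZ}, and then \eqref{hit} to the stray particles of $\omega\setminus S$. The expected energy gained in this way on $\Omega_{k+1}$, up to time $t$, is at most $C\int_{s_{k+1}}^t\E[\Phi;\Omega_{k+1}]$.

Thus $h=\E[\mathcal E+\mathcal J;\Omega_{k+1}]$ satisfies the hypothesis of Lemma \ref{gronwall}, with $h_0=\E[\mathcal W_{k+1}+3\mathcal J+\mathcal N_k;\Omega_{k+1}]$. It is finite, because only finitely many clouds remain. This proves \eqref{en1}.

For \eqref{en2}, we repeat the argument in the cavity system, with all the active particles regarded as stray and with $\mathcal J=0$. Deleting a pair only lowers the energy, and the starting value is at most $\mathcal W_{k+1}+CU_{k+1}^2\bar N_{k+1}$.
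\end{proof}

\subsection{The switching argument}
To each true seed we associate a \emph{nominal seed}. For $\mathcal S_{k_0}$, this is the root with the same velocities. For the following lists, it is computed from the records by the rule of the ideal shower, that is, by ignoring the displacements $\eps n$. True and nominal velocities coincide. At stage $k$, the positions differ by at most
\begin{equation}\label{offset}
\kappa_{k_0}^2r_{k_0}+\eps\,e^{Ck_0^4}\le2\kappa_k^2r_k.
\end{equation}

Let $O_i$ be the record of the $i$-th family of $\mathcal S_{k+1}$ if that family is regular at $s_k$, and a symbol $\dagger$ otherwise. The \emph{history} $H_i$ consists of $\1_{\Omega_{k_0}}$, the velocities of $\mathcal S_{k_0}$, all the outcomes $O$ of the previous stages, and $O_1,\dots,O_{i-1}$. It determines the $i$-th nominal seed. We denote by $Q_i$ the law of the ideal shower of that seed.

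\begin{proposition}\label{switch}
Let $k_*\le k<k_0$, and suppose that $\eps^2\E[\mathcal W_{k+1};\Omega_{k+1}]\le E_{k+1}$. Then
\[
\sum_i\E\Big[d_{TV}\big(\mathrm{Law}(O_i\,|\,H_i),Q_i\big);\ \Omega_{k+1},\ i\le\#\mathcal S_{k+1}\Big]\le G_k^{-5}\bar N_{k+1}.
\]
\end{proposition}

The proof uses a variant $Q^\eps$ of the ideal shower. In it, the new member is placed at $x+\eps n$, and the rate is $F_k(t,x+\eps n,v_*)((v-v_*)\cdot n)_+$. If the energy is about to exceed $G_k^4U_{k+1}^2$, we stop the process and say that it \emph{overflows}. Each added particle is extended back to time $0$ by free flight with its incoming velocity. We call this extension its \emph{incoming line}. Two paths \emph{touch} if, at some time, their distance is at most $\eps$.

The following lemma is proved in the Appendix.

\begin{lemma}\label{contact}
Use units in which $r_k=u_k=1$, so that $\eps\le\eta_k^{1/2}$. Fix a time $0\le\tau\le s_{k+1}-\sigma_{k+1}$ and a particle $(x,v)$ with $|v|\le11U_{k+1}$. Let it have a first collision at time $\tau$, distributed according to the measure
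\[
\lambda=\1_{|v_*|\le2U_{k+1}/\vartheta}\,((v-v_*)\cdot n)_+\,dn\,dv_*.
\]
Let the two particles move freely until $s_{k+1}$, and continue with $Q^\eps$. Under $\lambda\otimes Q^\eps$:
\begin{itemize}
\item[(i)] The showers in which two particles, incoming lines included, touch other than at their prescribed collision have measure $\la\kappa_k^{-3}\eps^{1/3}$.
\item[(ii)] Fix at most $P$ paths, of total length at most $P$, defined on subintervals of $[0,s_k]$. The showers in which one of these paths touches a member after time $s_{k+1}$, or touches the incoming line of a particle added after $s_{k+1}$, have measure $\la\kappa_k^8+\kappa_k^{-16}\eps^2P$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{switch}]
Let $\nu$ be the measure $\1_{\Omega_{k+1}}\1_{i\le\#\mathcal S_{k+1}}\P(d\omega)$ on pairs $(\omega,i)$. Its mass is at most $\bar N_{k+1}$. Given $(\omega,i)$, sample a shower $z$ with law $Q^\eps$ from the true $i$-th seed, independently of everything else.

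\emph{Step 1: $Q^\eps$ is close to $Q_i$.} As long as the two records agree, the velocities agree and the positions satisfy \eqref{offset}. For a freely transported cloud, the integral over $v$ of the modulus of its spatial gradient is at most $C\rho/(\kappa r)$. So, before overflow, the time integral of the total difference of the rates is $\la\kappa_k$. By Proposition \ref{ideal}(i), the ideal shower overflows with probability at most $L_k^2G_k^{-6}$. Hence $d_{TV}(Q^\eps,Q_i)$ and the probability that $z$ overflows are both at most $2L_k^2G_k^{-6}$.

\emph{Step 2: switching.} Let $S(z)$ be the set of initial points of the incoming lines of $z$. Let $\mathcal R(z)$ be the set of initial points of the background whose free flight runs into a member of $z$ during $(s_{k+1},s_k]$. Along a segment $x(t)$ of velocity $v$, the map
\begin{equation}\label{jac}
(t,n,v_*)\mapsto(x(t)+\eps n-tv_*,\,v_*)\qquad\text{has Jacobian}\qquad\eps^2|(v-v_*)\cdot n|.
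\end{equation}
Thus $m(\mathcal R(z))$ is at most the time integral $\mathcal I(z)$ of the total collision rate. On the other hand, the density of $Q^\eps$ is $e^{-\mathcal I(z)}$ times the product of the rates of the collisions of $z$. On showers without overflow or unprescribed contacts, $S(z)$ determines $z$. So on these showers, applying \eqref{jac} to each collision,
\begin{equation}\label{gain}
e^{m(\mathcal R(z))}\,Q^\eps(dz)\le m(dS),\qquad S=S(z).
\end{equation}

Say that $(\omega,i,z)$ is \emph{good} if the following hold.
\begin{itemize}
\item[(a)] The shower $z$ does not overflow.
\item[(b)] Its particles, with their incoming lines and the true past of the seed, have no unprescribed contact.
\item[(c)] Let $Y$ be the set of the other particles of the cavity system that touch a member of $z$ after $s_{k+1}$, or touch an incoming line of $z$. Then $Y\subset\mathcal R(z)$, and no particle of $Y$ has a collision in the cavity system during $[0,s_k]$.
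\end{itemize}
Say that it is \emph{clear} if in addition $Y=\emptyset$.

If $(\omega,i,z)$ is good, then $(\omega\setminus Y,i,z)$ is clear. If $(\omega,i,z)$ is clear, then $\omega\cup S(z)$ is non-overlapping, and its true evolution is the superposition of the cavity system and of $z$. In particular its $i$-th family is regular, with record $z$. Neither operation changes $\Omega_{k+1}$, the previous records, or the other families.

Write $H_i^c$ for the history computed in the cavity system. For $\Psi\ge0$, we obtain
\begin{align*}
\int\nu(d\omega,i)\int_{\rm good}\Psi(i,H_i^c,z)\,Q^\eps(dz)
&\le\int\nu(d\omega,i)\int_{\rm clear}\Psi(i,H_i^c,z)\,e^{m(\mathcal R(z))}\,Q^\eps(dz)\\
&\le\int\nu(d\omega,i)\,\Psi(i,H_i,O_i).
\end{align*}
The first inequality is \eqref{GNZ} applied to $Y$, since the subsets of $\mathcal R(z)$ have total measure $e^{m(\mathcal R(z))}$. The second follows from \eqref{gain} and from \eqref{GNZ} applied to $S$.

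The law of $(i,H_i^c,z)$ under $\nu\otimes Q^\eps$ and the law of $(i,H_i,O_i)$ under $\nu$ have the same mass. Their distance is therefore at most the mass of the triples that are not good, and the same holds for their marginals in $(i,H)$. In view of Step 1 and \eqref{sizes}, it now suffices to show that the triples satisfying (a) but violating (b) or (c) have mass at most $e^{-ck^5}\bar N_{k+1}$.

\emph{Step 3: cold particles.} Consider the clusters that are cold at time $s_k$ in the cavity system. Removing one of them does not change the seed. So we may apply \eqref{GNZ}, and integrate over the cluster with $z$ fixed.

An incoming line can be touched only by cold clusters of its own cloud. By Lemma \ref{cluster}, these have measure $\la\kappa_k+\eps/r_k$. A background particle without collisions that touches a member, but no incoming line, belongs to $\mathcal R(z)$ and is allowed by (c). By \eqref{hit}, the background clusters of at least two particles that run into a member have measure $\la\kappa_k$. The only other cold clusters within reach belong to swarms of the stages $k-J<j\le k+1$. By \eqref{hit} and \eqref{swarm}, they contribute $\la\mathsf p_j$. The total is at most $e^{-ck^5}\bar N_{k+1}$.

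\emph{Step 4: active particles.} By the hypothesis, \eqref{en2} and Lemma \ref{spont}, the pairs $(\omega,i)$ with $\mathcal E^i>\kappa_k^{-1}\eps^{-2}E_k$ have $\nu$-mass $\la\kappa_k\bar N_{k+1}$. We discard them.

From now on we use the units of Lemma \ref{contact}. The \emph{obstacles} are the paths of those particles of the cavity system that are active at $s_k$ and come within $\eps$ of $\mathcal B$. We leave out the projectile of the $i$-th seed, and we keep its target only up to the time $\tau$ of their collision. Each obstacle either has initial speed at least $e^{-Ck^4}$, or travels a distance at least $1$ in a time $\la1$. By conservation of energy, the number of obstacles and their total length are at most a deterministic number
\begin{equation}\label{P}
P\la\kappa_k^{-1}\eta_k\,\eps^{-2}.
\end{equation}

We now use the randomness of the collision that defines the seed. Apply \eqref{GNZ} to its projectile, which has not collided before, and change variables by \eqref{jac}. Let $\omega'$ be the configuration without the projectile, and let $j$ be the target. Neither particle collides during $(\tau,s_{k+1}]$. Hence the other particles of the cavity system move as in the evolution of $\omega'$ with $j$ deleted at time $\tau$. The obstacles are therefore determined by $(\omega',j,\tau)$, and they \emph{do not depend on} $(n,v_*)$.

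We keep the constraint \eqref{P}, drop the constraints on $(n,v_*)$, and bound the density of the projectile by its supremum. In this way $\nu$ is dominated by $\nu'(d\omega',j,d\tau)\otimes\lambda(dn\,dv_*)$, where
\[
\|\nu'\|\la\kappa_k^{-3}\bar N_{k+1}.
\]
Indeed, if $k+1<k_0$, then $\omega'\in\Omega_{k+2}$, and $j$ is a member of a family that is regular at time $\tau$. There are $\la\bar N_{k+2}\le\bar N_{k+1}$ such members, and we use \eqref{sup}. If $k+1=k_0$, there are on average $M_{k_0}\mathsf p_{k_0}$ possible targets. The density of the projectile is then $\la\mathsf p_{k_0}/\eps$, and $\tau\la\eps$, so that $\|\nu'\|\la\mu_{k_0}\le\bar N_{k_0}$.

By Lemma \ref{contact}, the remaining violations of (b) and (c) have mass
\[
\la\kappa_k^{-3}\bar N_{k+1}\big(\kappa_k^{-3}\eta_k^{1/6}+\kappa_k^8+\kappa_k^{-17}\eta_k\big).
\]
Since $\kappa_k=\eta_k^\gamma$ with $\gamma\le1/100$, this is at most $e^{-ck^5}\bar N_{k+1}$.
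\end{proof}

\subsection{Combining the energy estimate and the switching argument}

\begin{proof}[Proof of Theorem \ref{main}]
On an enlarged probability space we couple the true seeds with a genealogy of ideal showers. We start the latter from the nominal seeds of $\mathcal S_{k_0}$, and we declare these \emph{matched} with the true ones. By Lemma \ref{start}, its law is within $o(1)$ of that of the ideal genealogy.

On $\Omega_{k+1}$, take $i=1,2,\dots,\#\mathcal S_{k+1}$ in turn. Given the past, couple $O_i$ maximally with a record $O_i'$ of law $Q_i$. If the $i$-th true seed is matched, its ideal partner uses $O_i'$ as its shower. If moreover $O_i=O_i'$, their children are matched. All the other ideal seeds, and all the ideal seeds outside $\Omega_{k+1}$, use new independent showers.

Let $\Delta_k$ be the number of unmatched seeds of stage $k$, true or ideal. Put $\Theta_{k_0}=0$ and
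\[
\Theta_k=\E\Big[\frac{\Delta_k}{N_k}+\frac{\eps^2\mathcal W_k}{E_k};\ \Omega_{k+1}\Big],\qquad k<k_0.
\]
Suppose that $\Theta_{k+1}\le1$. Then Proposition \ref{switch} applies, so on $\Omega_{k+1}$ the expected number of indices with $O_i\ne O_i'$ is at most $G_k^{-5}\bar N_{k+1}$. Every family that is not regular is among these. A regular family has at most $CG_k^3g_k$ children, and its waste is at most $G_k^4U_{k+1}^2$. By Proposition \ref{ideal} and the Cauchy-Schwarz inequality,
\begin{gather*}
\E[\Delta_k;\Omega_{k+1}]\le L_kg_k\,\E[\Delta_{k+1};\Omega_{k+1}]+\big(CG_k^{-2}+L_kG_k^{-5/2}\big)g_k\bar N_{k+1},\\
\E[\mathcal J;\Omega_{k+1}]\le G_k^{-1}U_{k+1}^2\bar N_{k+1},\qquad
\E\Big[\sum W;\Omega_{k+1}\Big]\le(L_k+G_k^{-1})U_{k+1}^2\bar N_{k+1}.
\end{gather*}
Recall that $g_k\bar N_{k+1}=\Lambda_{k+1}^{22}N_k$ and $\eps^2U_{k+1}^2\bar N_{k+1}=\Lambda_{k+1}^{22}E_k/G_k$. Using \eqref{en1}, Lemma \ref{spont} and \eqref{sizes}, we obtain
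\[
\Theta_k\le L_k\Theta_{k+1}+G_k^{-2/3}.
\]
By downward induction, for all $k_*\le k<k_0$,
\[
\Theta_k\le\sum_{j\ge k}G_j^{-2/3}\prod_{k\le i<j}L_i\le G_k^{-1/2}.
\]

By Markov's inequality, there is an event of probability at most $\sum_{k\ge k_*}G_k^{-1/4}\le0.01$, outside of which
\begin{equation}\label{close}
\Omega_{k+1}\ \text{ implies }\ \frac{\Delta_k}{N_k}+\frac{\eps^2\mathcal W_k}{E_k}\le G_k^{-1/4},\qquad k_*\le k<k_0.
\end{equation}
Suppose that \eqref{close}, $\Omega_{k_0}$ and $\mathcal G$ hold. On $\Omega_{k+1}$ we then have $\#\mathcal S_k\le Z_k+\Delta_k\le\bar N_k$. So all the events $\Omega_k$ hold.

Given $T_*>0$, fix $k$ with $s_k<T_*$, and let $t\in I=(t_k+\sigma_k,s_k)$. The particles of $\mathcal S_k$ have the same velocities at times $t$ and $s_k$. The function $\phi_k$ vanishes on the velocities of cold particles, by Lemma \ref{cluster}(i). The remaining particles have energy at most $\mathcal W_k$ at time $t$, by the argument that gave \eqref{closure}. At most $16\mathcal W_k/U_k^2$ of them lie in the support of $\phi_k$. Therefore
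\[
\big|\eps^{-2}\pi_t^\eps(\phi_k)-\Sigma_k\big|\le2\Delta_k+16\,\mathcal W_k/U_k^2\le16\,G_k^{-1/4}N_k.
\]

By \eqref{sizes}, this error is less than a quarter of the gap $cN_k/\Lambda_k$ in Proposition \ref{random}. Hence there are two half-lines, at distance
\[
D=\frac{c\,\eps^2N_k}{2\Lambda_k}=\frac{cE_k}{2\Lambda_kU_k^2}
\]
from each other, each of which contains $\pi_t^\eps(\phi_k)$ with probability at least $0.14-o(1)$, uniformly in $t\in I$. The number $D$ does not depend on $k_0$. Every real number is at distance at least $D/2$ from one of the two half-lines, so \eqref{anti} holds with $\phi=2\phi_k/D$.
\end{proof}

\section{Appendix}

It remains to prove Lemmas \ref{yield} and \ref{contact}. We omit the index $k$ from $r,u,G,A,\ell,U$ and $\kappa$.

\begin{proof}[Proof of Lemma \ref{yield}]
We first note that the integrated collision rate along any straight line is at most $CA$. Indeed, in the coordinates \eqref{comoving} of a cloud of radius $r'$, the rate is at most $C\rho(|\xi|+w)(1+t/T)^{-4}\1_{|y|\le2r'}$. Its time integral is at most $C\rho r'$. So any prescribed free flight is completed with probability at least $e^{-CA}$.

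We follow one line of descent, chosen according to energy, in the manner of \cite{LPP}. Under the law $\tilde\P$, a single particle collides at the rate of Definition \ref{shower}. Its new velocity $v'$ has density $2|v'|^2/(|v|^2+|v_*|^2)$ with respect to the uniform probability on the sphere with diameter $[v,v_*]$. Start it from the particle that makes the seed useful. By (S), the expected number of members whose ancestral path belongs to a set $\mathcal A$ is at least
\begin{equation}\label{spine}
\tilde\E\Big[\1_{\mathcal A}\prod_{\rm collisions}\frac{|v|^2+|v_*|^2}{|v'|^2}\Big]\ge\tilde\E\Big[\1_{\mathcal A}\frac{|v_{\rm initial}|^2}{|v_{\rm final}|^2}\Big].
\end{equation}
We construct $\mathcal A$ in three steps.

\emph{Entry.} Let $X=10r(\e_1+\e_2)$. The initial line passes within $r/50$ of $X$ before time $r/u$. With probability at least $e^{-CA}$, the first collision occurs in $B(X,r/10)$.

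\emph{Slowing down.} In $B(X,r/3)$, and up to time $s_k$, the background consists of the reservoir alone. Its speeds are at most $2G^{-2}u$, and its spatial density is constant up to a factor $1+O(G^{-1})$. So a particle of speed at least $u$ collides at rate $(1+O(G^{-1}))/l$ per unit length, where $l=cr/A$. To estimate events prior to the exit from this ball, we may extend the medium to all of space with the same properties.

Let $x_i$ be the collision points, $v_i$ the outgoing velocities and $\hat v_i=v_i/|v_i|$. We stop when $|v_i|\le10^4u$. If $v_*=0$, then $s=|v'|^2/|v|^2$ has density $2s$ on $[0,1]$, and the cosine of the deflection is $\sqrt s$. Therefore, conditionally on the past and before stopping,
\[
\tilde\E|v_{i+1}|^2\le\tfrac34|v_i|^2,\qquad\tilde\E\,\hat v_{i+1}=\tfrac45\hat v_i+O(G^{-1}),\qquad\tilde\E(x_{i+1}-x_i)=l\hat v_i+O(lG^{-1}).
\]

By the first relation, we stop within $Ck^4$ steps with probability at least $0.9$. By the other two, $x_i+5l\hat v_i$ is a martingale up to a drift $O(l/G)$ per step, and its increments have second moments at most $Cl^2$. By Doob's inequality, the particle leaves $B(X,r/4)$ during these steps with probability at most $Ck^4/A^2=C/k$. By Markov's inequality, these steps take longer than $k^4r/u$ with probability at most $C/A$.

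Moreover, on the sphere with diameter $[v,v_*]$, the variable $|v'|^2$ is uniformly distributed on an interval containing $[|v_*|^2,|v|^2]$. So the collision at which we stop leaves a speed below $10^3u$ with conditional probability at most $10^{-4}$. Altogether, with probability at least $\frac12$, the particle is at some time $t\le2k^4r/u$ in $B(X,r/4)$, with a speed in $[10^3u,10^4u]$.

\emph{Exit.} A collision with $v_*=0$ can turn the velocity by any angle $\psi<\pi/2$, in any direction, and it then multiplies the speed by $\cos\psi$. Choose $\cos^3\psi=10u/|v|$, so that $\pi/3<\psi<\pi/2$. Any two points of $\mathbb S^2$ are joined by three arcs of length $\psi$. By continuity and compactness, the following event has probability at least $c$: three further collisions occur in $B(X,r/3)$ within time $r/u$, and they bring the velocity within $u/10$ of $10u\e_3$.

With probability at least $e^{-CA}$, the particle then moves freely until time $t_k-\ell/(10U)$. Since $k^4r/u=k^4t_k/G$, it is then within $\ell/5$ of $10\ell\e_3$.

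By \eqref{spine}, the expected number of members in this state is at least $e^{-CA}U_{k+1}^2/u^2$. During the next interval of length $\ell/(5U)$, each of them lies in a region where the beam has spatial density at least $cG^{-5}/\ell$. So it is struck with probability at least $cG^{-5}$. This proves the lemma, since $G^{-5}U_{k+1}^2/u^2=g_k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{contact}]
Before overflow, the times, the speeds and the number of members are all $\la1$. We also have $\sigma_{k+1}^{-1}\la1$ and, by \eqref{sup}, $F_k\la\kappa^{-3}$. Thus the collision rate of a member is
\begin{equation}\label{major}
\la\kappa^{-3}\,\1_{|v_*|\le2U_{k+1}}((v-v_*)\cdot n)_+\,dn\,dv_*.
\end{equation}

(i) Prolong all the segments and incoming lines to straight lines defined for all times. Each collision takes place on an existing line, its parent, and creates three new lines: one incoming and two outgoing. Consider any straight line in velocity space, which may depend on the time and on the past. By (S) and \eqref{major}, the collisions for which one of the three new velocities lies within $\delta$ of that line have rate $\la\kappa^{-3}\delta$. The same bound holds for the collisions in which two of $v,v_*,v',v_*'$ are within $\delta$ of each other. Both bounds also hold for the measure $\lambda$.

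Take $\delta=\eps^{1/3}$. Outside a set of measure $\la\kappa^{-3}\delta$, any two lines have relative speed at least $\delta$. They are then within $\delta^2$ of each other for a time at most $2\delta$. So, outside another set of measure $\la\kappa^{-3}\delta$, every collision takes place at distance at least $\delta^2$ from all the existing lines other than its parent.

If a new line touches one of these, its relative velocity lies within a distance $\la\eps/\delta^2=\delta$ of the line spanned by the relative position. This again has measure $\la\kappa^{-3}\delta$. The only pairs left are lines attached to the same collision. These approach each other before it and separate after it, so they have no unprescribed contact.

(ii) By (C), the first collisions with an outgoing velocity within $\kappa^4$ of $v$ have measure $\la\kappa^8$. We discard them. We also ignore the displacements $\eps n$ in the positions, which moves these by $\la\eps$.

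Call the two segments leaving the first collision generation $1$. The two segments leaving the end of a segment of generation $j$ belong to generation $j+1$. Fix $t\in[s_{k+1},s_k]$. Let $\lambda_j$ be the mean measure of the positions at time $t$ of the prolonged segments of generation $j$ that start before $t$. By (C), and since $t-\tau\ge\sigma_{k+1}$, the measure $\lambda_1$ has density $\la\kappa^{-4}$.

Consider a segment that ends at time $t'$, and fix $v_*$. At time $t$, the displacement between the prolongation of this segment and that of the outgoing segment with velocity $v'$ is
\[
y=-(t-t')((v-v_*)\cdot n)n,\qquad dy=|y|^2((v-v_*)\cdot n)_+\,dt'\,dn.
\]
By (S), the other outgoing segment has the same law under \eqref{major}. Hence
\[
\lambda_{j+1}\la\kappa^{-3}\,\mathsf k*\lambda_j,\qquad\mathsf k(y)=|y|^{-2}\1_{|y|\le e^{Ck^4}}.
\]
Since $\|\mathsf k\|_{L^1}\la1$, the densities of $\lambda_1,\dots,\lambda_4$ are $\la\kappa^{-13}$. By Young's inequality, $\|\mathsf k^{*4}\|_{L^\infty}\le\|\mathsf k\|_{L^{4/3}}^4\la1$. So for $j\ge5$ the density of $\lambda_j$ is $\la\kappa^{-12}\|\lambda_{j-4}\|$, uniformly in $j$. Since $\sum_j\|\lambda_j\|\la1$, the measure $\sum_j\lambda_j$ has density $\la\kappa^{-13}$.

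For a fixed collision time $t'$ and a fixed $v_*$, the position of an incoming line at any given time is a translate of the position of its parent at $t'$. By \eqref{major}, the prolonged incoming lines therefore have mean density $\la\kappa^{-16}$ at every time.

Finally, cut the given paths into $\la P/\eps$ pieces of duration and length at most $\eps$. A contact with one piece forces some prolonged line to be within a distance $\la\eps$ of the end of that piece, at its final time. This has measure $\la\kappa^{-16}\eps^3$. Summing over the pieces proves (ii).
\end{proof}

\end{document}
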